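\documentclass{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage{fullpage}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\title{Obstructions for three-coloring graphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the largest minimum degree of a 4-critical graph on $n$ vertices has order $n/\log n$, and that the same holds for the largest connectivity.
In contrast, there are 5-critical graphs whose connectivity is linear in $n$.
These results answer a question of Erd\H{o}s and prove a conjecture of Dirac.
\end{abstract}

\section{Introduction}

A \emph{$k$-coloring} of a graph assigns to each vertex a color from $[k]=\{1,\ldots,k\}$ so that no edge is monochromatic.
A graph of chromatic number $k$ is \emph{$k$-critical} if all its proper subgraphs have a $(k-1)$-coloring, and \emph{$k$-vertex-critical} if all its proper induced subgraphs do.
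A graph has no 3-coloring exactly when it has a 4-critical subgraph, so the 4-critical graphs are the \emph{obstructions} for three-coloring.
Throughout, graphs are finite and simple, connectivity means vertex connectivity, and logarithms are to base~2.

No useful description of all obstructions is expected, because 3-colorability is NP-complete.
One therefore asks which structural restrictions leave only finitely many of them.

For one forbidden induced subgraph this is well understood.
Chudnovsky, Goedgebeur, Schaudt and Zhong~\cite{CGSZ} proved that the class of graphs with no induced six-vertex path has exactly 24 minimal members that are not 3-colorable.
They later determined all graphs $H$ for which only finitely many 4-vertex-critical graphs have no induced copy of $H$~\cite{CGSZ2}.
Rz\k{a}\.zewski~\cite{Rza} recently completed this classification for every number of colors.

Another classical restriction is density.
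Call a graph on $n$ vertices \emph{$\gamma$-dense} if its minimum degree is at least $\gamma n$.
Edwards~\cite{Edw} showed that 3-colorability of $\gamma$-dense graphs can be decided in polynomial time for every fixed $\gamma>0$.
There are infinitely many dense 4-vertex-critical graphs: the graphs of Pokrovskiy presented in~\cite{CGSZ} have $3r+1$ vertices and are $(r+2)$-regular.

Whether there are infinitely many dense 4-critical graphs is an old problem.
In 1952, Dirac~\cite{Dir} observed that the join of two odd cycles of equal length is 6-critical and has minimum degree above $n/2$.
Toft~\cite{Toft70} found 4-critical graphs with more than $n^2/16$ edges, but they have vertices of degree three.
Erd\H{o}s asked whether the minimum degree of a 4-critical graph can be linear in $n$, and the question has been open for 5-critical graphs too; see~\cite{Erd}, \cite[Chapter~5]{JT} and~\cite[Problem~1032]{Bloom}.
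To our knowledge, the best construction is the one found in 1972 by Simonovits~\cite{Sim} and by Toft~\cite{Toft72}, with minimum degree of order $n^{1/3}$, and the known upper bounds are linear.
For instance, Luo, Ma and Yang~\cite{LMY} proved that large 4-critical graphs have fewer than $0.164n^2$ edges.
Dirac also conjectured that there is an $r$-connected 4-critical graph for every $r$.
Dobrynin, Mel'nikov and Pyatkin~\cite{DMP} discuss this conjecture and verify it for several small values of $r$.

Our main result answers the question of Erd\H{o}s in the negative, determines the correct order of magnitude, and proves Dirac's conjecture.

\begin{theorem}\label{thm:four}
There is a constant $\gamma>0$ such that the following holds.
\begin{enumerate}[(a)]
\item Every 4-critical graph on $n$ vertices has minimum degree at most $(8+o(1))\,n/\log n$.
\item For every sufficiently large $n$ there is a 4-critical graph on $n$ vertices whose connectivity, and hence minimum degree, is at least $\gamma n/\log n$.
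\end{enumerate}
\end{theorem}

With one more color, the answer is positive.

\begin{theorem}\label{thm:five}
There is a constant $\gamma>0$ such that for every sufficiently large $n$ there is a 5-critical graph on $n$ vertices whose connectivity is at least $\gamma n$.
\end{theorem}

We make no attempt to optimize the constants.
The 3-critical graphs are the odd cycles, and adding a universal vertex to a $k$-critical graph gives a $(k+1)$-critical graph.
So we obtain the following dichotomy.

\begin{theorem}
Let $k\ge 3$. The number of $\gamma$-dense $k$-critical graphs is finite for every $\gamma>0$ if and only if $k\le 4$.
\end{theorem}

\subsection{Sketch of the proof}

The proof has two independent parts.

\begin{enumerate}
\item In Section~\ref{sec:upper} we show that a dense graph with no 3-coloring has a sparse subgraph with no 3-coloring.
We work with lists of colors.
A vertex with three available colors has two colors whose choice shortens many other lists.
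We tentatively give every such vertex its remaining color, which leaves a problem with lists of size at most two.
If that problem has no solution, at most two of the tentative choices are responsible.
This leads to four branches, each of which makes substantial progress.

\item The constructions are given in Sections~\ref{sec:trees} and~\ref{sec:lower}.
They start from the mechanism of Toft's graph~\cite{Toft70}: sparse gadgets force an exceptional color on both sides of a dense bipartite graph, and this makes its edges indispensable.
The difficulty is that the vertices of the gadgets have small degree.
\begin{enumerate}[(a)]
\item We arrange dense bipartite graphs in a cycle of layers, and build the gadgets for each layer out of the vertices of the preceding layer.
To make room for them we split vertices into groups, an idea that goes back to~\cite{Sim,Toft72}.
\item A control graph of bounded size decides which layer is currently working.
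The use of powers of a complete graph to prescribe colorings is due to Greenwell and Lov\'asz~\cite{GL}.
\item Our gadgets are binary trees.
With three colors, different levels of a tree have to be placed in different bipartite graphs, which costs a factor of $\log n$.
With four colors this is unnecessary.
\end{enumerate}
\end{enumerate}

The two parts are combined in Section~\ref{sec:proof}.

\section{Sparse obstructions in dense graphs}\label{sec:upper}

The upper bound comes from the following certifying algorithm.

\begin{lemma}\label{lem:sparse}
Let $G$ be a graph with $n$ vertices and minimum degree $\delta\ge1$.
In time $2^{8n/\delta}n^{O(1)}$ one can find either a 3-coloring of $G$, or a subgraph of $G$ that is not 3-colorable and has at most $27n\cdot 2^{8n/\delta}$ edges.
\end{lemma}

The usual approach to dense graphs is to guess the colors of a small dominating set~\cite{Edw,MS}.
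It has an extra factor of $\log\delta$ in the exponent, and with that factor no bound on the minimum degree of a 4-critical graph would follow.

\subsection{Preparation}

Given lists $L(v)$ of colors, an \emph{$L$-co\-lor\-ing} is a coloring in which each vertex $v$ receives a color from $L(v)$.
The next lemma records what the standard algorithm for 2-satisfiability~\cite{EIS} finds when it fails; compare the propagation paths of~\cite{CGSZ2}.

\begin{lemma}\label{lem:twolists}
Let $G$ be a graph on $n$ vertices with lists $L$ of size one or two.
In polynomial time one can find either an $L$-coloring of $G$, or a subgraph that has no $L$-coloring, has at most $2n$ edges, and has at most two vertices with a list of size one.
\end{lemma}

\begin{proof}
Suppose that some vertices, the \emph{sources}, are colored, and that all others have lists of size two.
To \emph{propagate} means to repeat the following step as long as possible.
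If an uncolored vertex $v$ has a colored neighbor $u$ whose color is in $L(v)$, give $v$ the other color of its list and call $u$ the parent of $v$.

If a monochromatic edge appears, take it together with the two paths along parents from its ends to the sources.
This subgraph has at most $n$ edges and at most two sources, and it has no $L$-coloring that extends the colors of these sources.
We then say that the propagation \emph{fails}.
Otherwise, every $L$-coloring of the uncolored part is compatible with the colors already assigned.

First propagate from the vertices with lists of size one.
If this fails, we are done.
Otherwise keep the assigned colors and delete the colored vertices.
Now pick a remaining vertex and propagate from it, separately for each of its two colors.
If both attempts fail, the union of the two subgraphs is as required.
If one succeeds, keep its colors, delete the colored vertices, and repeat.
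\end{proof}

\subsection{The branching algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
The following recursive procedure takes lists $L(v)\subseteq[3]$ and records some edges of $G$.
Initially all lists are $[3]$.

\begin{enumerate}
\item While there is an edge $uv$ with $L(u)=\{a\}$ and $a\in L(v)$, remove $a$ from $L(v)$ and record $uv$.
If some list becomes empty, end this call.

\item Call a vertex $z$ \emph{full} if $|L(z)|=3$.
By step~1, every neighbor of a full vertex $z$ has a list of size at least two, and this list meets every pair of colors.
So we may choose a color $a(z)$ such that each of the other two colors lies in the lists of at least $\delta/2$ neighbors of $z$.
Let $L'(z)=\{a(z)\}$ if $z$ is full, and let $L'$ agree with $L$ elsewhere.

\item Apply Lemma~\ref{lem:twolists} to $L'$.
If it finds a coloring, output it and stop.
Otherwise it finds a subgraph $H$ with at most two full vertices.
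Record the edges of $H$.
For every full vertex $z$ of $H$ and every color $a\ne a(z)$, call the procedure on the lists obtained from $L$ by replacing $L(z)$ with $\{a\}$.
\end{enumerate}

In a call that reaches step~2, the sum $\sum_v|L(v)|$ at that point lies between $n$ and $3n$.
By the choice of $a(z)$, it is smaller by at least $\delta/2$ than the corresponding sum in the parent call.
Hence the recursion has depth at most $4n/\delta+1$.
Each call has at most four children, so there are at most $\frac{16}{3}\cdot4^{4n/\delta}$ calls.
Each call takes polynomial time and records at most $3n+2n$ edges.
This gives the stated bounds.

Suppose that no coloring is output, but the spanning subgraph formed by the recorded edges has a 3-coloring $\psi$.
Consider a deepest call whose input lists are respected by $\psi$.
As $\psi$ is proper on the edges recorded in step~1, it also respects the lists after that step, so the call reaches step~3.
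Since $H$ has no $L'$-coloring, $\psi(z)\ne a(z)$ for some full vertex $z$ of $H$.
Then $\psi$ respects the input lists of a child of this call, a contradiction.
\end{proof}

\section{Switching trees}\label{sec:trees}

Our gadget is a list version of the familiar gadgets that express disjunctions by 3-colorings.
A \emph{switching tree} is a rooted tree with the following additional structure.
\begin{enumerate}[(a)]
\item The vertices of even depth are called \emph{nodes}, and those of odd depth \emph{links}.
\item Every link is either \emph{left} or \emph{right}, and has at most one child.
\item Every node is either a \emph{fork} or \emph{plain}.
A fork has exactly two children, one left and one right.
All children of a plain node, if it has any, are left.
The root is a fork.
\end{enumerate}
We define lists $\Lambda$ as follows.
The root has the list $\{2,3\}$, and the other forks have $\{1,2,3\}$.
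Plain nodes and left links have $\{1,2\}$, and right links have $\{1,3\}$.

A \emph{run} is a subtree $R$ that contains the root, exactly one child of each of its forks, and all children of each of its other vertices.
The \emph{run coloring} of $R$ is the following assignment of colors to the whole tree.
Outside $R$, nodes get color~1, left links color~2, and right links color~3.
In $R$, links get color~1 and plain nodes color~2.
A fork of $R$ gets color~2 if its left child is in $R$, and color~3 otherwise.

\begin{lemma}\label{lem:switch}
In a switching tree, every run coloring is a $\Lambda$-coloring.
Conversely, for every $\Lambda$-coloring there is a run whose links all have color~1 and whose plain nodes all have color~2.
\end{lemma}

\begin{proof}
A run coloring respects the lists.
If both ends of an edge are in the run, or both are outside it, then exactly one of them has color~1.
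Every other edge joins a fork of the run to its unused child, and has the colors 2 and 3.

Now take any $\Lambda$-coloring.
The root does not have color~1.
If a node has color~2, its left children have color~1.
If a node has color~3, it is a fork and its right child has color~1.
The child of a link of color~1 does not have color~1.
Following these implications from the root gives the run.
\end{proof}

For $p\ge2$, take a rooted binary tree with $p$ leaves and height $\lceil\log p\rceil$ in which every inner vertex has a left and a right child.
Subdivide each edge once, by a left or right link accordingly.
We call the resulting switching tree a \emph{fan-out}, and its $p$ leaves, which are plain nodes, its \emph{ends}.
It has fewer than $4p$ vertices, and its runs are the paths from the root to the ends.

Let $N=2^d$ with $d\ge1$.
A \emph{2-selector} is a fan-out with $N$ ends.
A \emph{1-selector} is obtained from a 2-selector by giving each end one child, a left link.
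For $c\in\{1,2\}$, the $N$ leaves of a $c$-selector are called \emph{$c$-triggers}.
Thus 1-triggers are left links, 2-triggers are plain nodes, and a $c$-trigger has color $c$ in a run coloring exactly when it belongs to the run.

\section{Highly connected obstructions}\label{sec:lower}

Fix $q\in\{3,4\}$.
An edge $e$ of a graph $G$ with no $q$-coloring is \emph{critical} if $G-e$ has a $q$-coloring.
Both of our constructions are contained in the following lemma.

\begin{lemma}\label{lem:construction}
There is a constant $\gamma>0$ such that for every sufficiently large $n$ there is a graph $G$ on $n$ vertices with the following properties.
The graph $G$ is not $q$-colorable, and its critical edges form a spanning subgraph of connectivity at least $\gamma n/\log n$ if $q=3$, and at least $\gamma n$ if $q=4$.
\end{lemma}

After two preparatory lemmas we build a graph $G_0$ (Claim~\ref{clm:place}).
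We then define assignments of $q$ colors to $G_0$, each with a single monochromatic edge (Claims~\ref{clm:available} and~\ref{clm:oneedge}).
Finally, we add edges that are compatible with all these assignments but exclude every $q$-coloring (Claims~\ref{clm:lists} and~\ref{clm:notcolorable}), and we estimate the connectivity (Claim~\ref{clm:connected}).

\subsection{Preparation}

For a finite non-empty set $I$, we regard $[q]^I$ as a graph in which two words are adjacent if they differ in every coordinate.
Sets of words are regarded as induced subgraphs.

\begin{theorem}[Greenwell and Lov\'asz~\cite{GL}]\label{thm:GL}
For $q\ge3$, every $q$-coloring of $[q]^I$ has the form $h\mapsto\pi(h_s)$ for some $s\in I$ and some permutation $\pi$ of $[q]$.
\end{theorem}

We need a subgraph with the same property in which every word is constant on some interval.
For $s\in\mathbb Z_m$, the \emph{window at $s$} is the set $\{s-2,\ldots,s+2\}$.

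\begin{lemma}\label{lem:words}
Let $m=20(q-1)$. There is a set $W\subseteq[q]^{\mathbb Z_m}$ such that
\begin{enumerate}[(a)]
\item every $q$-coloring of $W$ has the form $h\mapsto\pi(h_s)$ for some $s\in\mathbb Z_m$ and some permutation $\pi$;
\item every word of $W$ is constantly 1 or constantly 2 on some window; and
\item for $c\in\{1,2\}$, every word that is constantly $c$ outside some window belongs to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $\mathbb Z_m$ into consecutive intervals $J_1,J_2,J_3,J_4$ of length $5(q-1)$.
For odd $i$, let $Q_i\subseteq[q]^{J_i}$ consist of the constant word 1 and the $q-1$ rows of a Latin square on $\{2,\ldots,q\}$, with every entry repeated five times.
For even $i$, define $Q_i$ in the same way with the colors 1 and 2 exchanged.
Each $Q_i$ is a clique of size $q$.
Let $W_i$ be the set of words whose restriction to $J_i$ lies in $Q_i$, and let $W=W_1\cup\dots\cup W_4$.
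Then (b) is clear.
A window misses one of $J_1,J_3$ and one of $J_2,J_4$, which gives (c).

Let $\psi$ be a $q$-coloring of $W$.
Forgetting all but one of the coordinates in $J_i$ is an isomorphism from $W_i$ to a graph of the form $[q]^I$.
By Theorem~\ref{thm:GL}, there are $s_i$ and $\pi_i$ with $\psi(h)=\pi_i(h_{s_i})$ for all $h\in W_i$.
Let $i\neq j$.
On $W_i\cap W_j$, two distinct coordinates take all $q^2$ pairs of values, unless both lie in $J_i$ or both lie in $J_j$.
Hence
\begin{equation}\label{eq:coordinates}
(s_i,\pi_i)=(s_j,\pi_j),\qquad\text{or}\qquad s_i,s_j\in J_i,\qquad\text{or}\qquad s_i,s_j\in J_j .
\end{equation}
In particular, we can fix $i$ with $s_i\notin J_i$.
We show that $\psi(h)=\pi_i(h_{s_i})$ holds on $W_j$ for every $j\neq i$.
By~\eqref{eq:coordinates}, we may assume that $s_i,s_j\in J_j$.
Then, on $W_j$, both sides depend only on the restriction of $h$ to $J_j$.
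They agree on $W_i\cap W_j$, where this restriction takes every value in $Q_j$.
This proves (a).
\end{proof}

Put $\varepsilon=\frac12\cdot400^{-3}$.

\begin{lemma}\label{lem:block}
Let $N$ be sufficiently large, and let two disjoint sets each be partitioned into $N$ non-empty groups of size at most $400$.
There is a bipartite graph with these two sets as sides that has exactly one edge between any two groups on opposite sides, and that remains connected after the deletion of any set of fewer than $\varepsilon N$ vertices.
\end{lemma}

\begin{proof}
Choose the edge between each two opposite groups uniformly and independently at random.
Consider two vertices in different groups on the same side.
Each opposite group contains a common neighbor of them with probability at least $400^{-3}=2\varepsilon$, independently of the other groups.
By Chernoff's inequality, they have fewer than $\varepsilon N$ common neighbors with probability at most $e^{-\varepsilon N/4}$.
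There are $O(N^2)$ such pairs, so for some outcome all of them have at least $\varepsilon N$ common neighbors.

Delete fewer than $\varepsilon N$ vertices.
On each side, at least two groups still contain a vertex.
Any two remaining vertices in different groups on the same side still have a common neighbor.
So the remaining graph is connected.
\end{proof}

\subsection{The construction}

Take $m$ and $W$ from Lemma~\ref{lem:words}, and let $w=|W|$.
For each $h\in W$, fix $t(h)\in\mathbb Z_m$ and $c(h)\in\{1,2\}$ such that $h$ is constantly $c(h)$ on the window at $t(h)$.

For an integer $d\ge1$, put
\[
N=2^d,\qquad
b=\begin{cases}w+10d&\text{if }q=3,\\ w&\text{if }q=4,\end{cases}
\qquad g(d)=6mbN .
\]
Given a large $n$, let $d$ be maximal with $w+100g(d)\le n$.
Since $g(d+1)\le4g(d)$, we have $n<w+400g(d)$.
As $d\le\log n$, it follows that
\begin{equation}\label{eq:N}
N=\Omega(n/\log n)\ \text{ if } q=3,\qquad\text{and}\qquad N=\Omega(n)\ \text{ if } q=4 .
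\end{equation}

\paragraph{Blocks and layers.}
Take $n-w$ vertices outside $W$, and divide them into $g(d)$ \emph{groups} with sizes between $100$ and $400$.
From these groups, form $3mb$ disjoint bipartite graphs as in Lemma~\ref{lem:block}, called \emph{blocks}.
Denote the sides of a block $B$ by $X(B)$ and $Y(B)$, and let $X=\bigcup_B X(B)$ and $Y=\bigcup_B Y(B)$.
Divide the blocks into $m$ \emph{layers}, indexed by $\mathbb Z_m$, and number the blocks of each layer $1,\ldots,3b$.
In each layer, the first $b$ blocks are called \emph{left}, the next $b$ \emph{right}, and the last $b$ \emph{middle}.

\paragraph{Trees.}
For each $s\in\mathbb Z_m$ we define an abstract switching tree $T_s$.
Start from a fan-out with one end for each block of layer $s+1$, and one end for each word $h\in W$ with $t(h)=s$.
\begin{itemize}
\item Give the end for a block $B$ two children, both left links.
Attach a new 1-selector below the first and a new 2-selector below the second, so that the root of each selector is the child of the link.
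These are the selectors \emph{of $B$}.
\item Give the end for a word $h$ one child, a left link, and attach a new $c(h)$-selector below it.
This is the selector \emph{of $h$}.
\end{itemize}
We likewise speak of the triggers of $B$ and of $h$.
All triggers are leaves of $T_s$.
The initial fan-out has at most $3b+w\le4b$ ends, so
\[
|V(T_s)|\le 4b\,(4+2+5N+4N)\le40bN .
\]
We also need one extra vertex for each block of layer $s+1$, called its \emph{guard}.

\begin{claim}\label{clm:place}
For every $s$, the vertices of $T_s$ and the guards of the blocks of layer $s+1$ can be identified with distinct vertices of layer $s$ so that the following holds.
\begin{enumerate}[(a)]
\item Nodes lie in the $X$-sides of middle blocks.
Left links and guards lie in the $Y$-sides of left blocks.
Right links lie in the $Y$-sides of right blocks.
\item The 1-triggers of block $i$ of layer $s+1$ lie in block $\lceil i/3\rceil$ of layer $s$.
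\item If $q=3$, then no block contains two nodes of the same run, and no block contains both a 2-trigger of a left block and a 2-trigger of a right block.
\end{enumerate}
\end{claim}

\begin{proof}
Every side of a block has at least $100N$ vertices.
Condition (b) puts $3N$ vertices into each left block.
Since $40bN+3b\le100bN$, there is room for all other links and for the guards.
If $q=4$, the nodes can be placed arbitrarily subject to (a).

Let $q=3$.
Distinguish three types of nodes: those in a 1-selector, those in the 2-selector of a left block, and all others.
Partition the nodes into classes according to type and depth.
If two nodes of a run have the same depth, then one lies in a 1-selector and the other in a 2-selector.
So (c) holds provided that each block receives nodes from only one class.
The nodes have at most $\lceil\log 4b\rceil+d+2\le2d$ different depths, as $d$ is large.
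Thus there are at most $6d$ classes.
Cutting them into pieces of size at most $100N$, we need at most $6d+0.4b\le b$ pieces.
We use a separate middle block for each piece.
\end{proof}

\paragraph{Edges.}
Make these identifications for every $s$.
The graph $G_0$ has vertex set $W\cup X\cup Y$.
It contains all edges of $W$, of the blocks, and of the trees $T_s$, together with the following edges.
\begin{itemize}
\item For each block $B$, match its $N$ 1-triggers with the groups of $X(B)$, and its $N$ 2-triggers with the groups of $Y(B)$.
Join each of these triggers to all vertices of the group matched with it.
\item Join the guard of each block $B$ to all vertices of $X(B)$.
\item Join each word of $W$ to its $N$ triggers.
\end{itemize}
The sets $X$ and $Y$ are stable, and every block is an induced subgraph of $G_0$.
For later use, we list the neighbors of a vertex $y\in Y$ in layer $t$:
\begin{itemize}
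\item[(N1)] vertices in the $X$-side of its own block;
\item[(N2)] the 2-trigger matched with its group, which lies in layer $t-1$;
\item[(N3)] if $y$ is a link, its parent in $T_t$, which is not a trigger, and at most one child;
\item[(N4)] if $y$ is a 1-trigger or a guard, either vertices in the $X$-side of one block of layer $t+1$, or one word $h$ with $t(h)=t$ and $c(h)=1$. In this case $y$ has no child.
\end{itemize}
If $y$ lies in a middle block, only (N1) and (N2) occur.

\subsection{Colorings with one monochromatic edge}

Fix $s\in\mathbb Z_m$ and a run $R$ of $T_s$.
Call layer $t$ \emph{far} if $t$ is not in the window at $s$.
If the triggers of a word $h$ lie in a layer that is not far, then $h_s=c(h)$.

The run contains exactly one end of the initial fan-out.
If this is the end for a block $B$, then $R$ contains one 1-trigger and one 2-trigger of $B$.
Let $X_R\subseteq X(B)$ and $Y_R\subseteq Y(B)$ be the groups matched with them, and let $e_R$ be the unique edge between these groups.
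If it is the end for a word $h$, then $R$ contains one trigger $u$ of $h$, and we put $e_R=uh$ and $X_R=Y_R=\emptyset$.
Every edge of a block, and every edge between a word and one of its triggers, equals $e_R$ for some $s$ and $R$.

We define $\varphi_R:V(G_0)\to[q]$.
A word $h\in W$ gets color $h_s$.
A vertex of $X$ gets color~1 unless one of the following rules applies, in which case we call it \emph{marked}.
\begin{itemize}
\item[(X1)] A node of $R$ gets its color, 2 or 3, from the run coloring.
\item[(X2)] If $B$ is a left block of layer $s$, the vertices of $X(B)$ and the 2-triggers of $B$ get color~3.
If $B$ is a right block of layer $s$, they get color~2.
\item[(X3)] The vertices of $X_R$ get color~3.
\item[(X4)] The 2-triggers of a word $h$ with $h_s=1$ get color~3.
\end{itemize}
No vertex is covered by two rules.
Indeed, (X1) concerns the middle blocks of layer $s$, (X2) the other blocks of layer $s$ and the middle blocks of layer $s-1$, (X3) layer $s+1$, and (X4) far layers.
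Note that no vertex in layer $s-2$ or $s+2$ is marked, and that color~2 appears on $X$ only in the layers $s-1$ and $s$.
By Claim~\ref{clm:place}(c), we also have the following.
\begin{equation}\label{eq:oneblock}
\mbox{\em If $q=3$, then all marked vertices in the same block have the same color.}
\end{equation}
The vertices of $Y$ are colored last.
\begin{itemize}
\item[(Y1)] A vertex of $Y$ in a left or right block of layer $s$ gets color~1 if it is in $R$.
Otherwise it gets color~2 in a left block, and color~3 in a right block.
\item[(Y2)] The vertices of $Y_R$ get color~3.
\item[(Y3)] Every other vertex of $Y$ gets the smallest color in $\{2,\ldots,q\}$ that appears on none of its neighbors in $G_0$.
\end{itemize}
On $T_s$, the map $\varphi_R$ is the run coloring of $R$.

\begin{claim}\label{clm:available}
In (Y3) a color is always available, and in layer $s+1$ this color is 2.
\end{claim}

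\begin{proof}
Let $y$ be a vertex of layer $t$ to which (Y3) applies.
We may assume that $y$ has a neighbor of color~2.
We have to show that $t\ne s+1$ and that another color is available.

Suppose first that $y$ is adjacent to a word of color~2.
Then $y$ is a 1-trigger of this word, so it lies in a left block, and layer $t$ is far.
Its other neighbors are vertices of its own block, its parent, and a 2-trigger of a block.
Rule (X4) applies to none of them.
Neither do the other rules, since $t-1,t\notin\{s-1,s,s+1\}$.
So color~3 is available.

Otherwise $y$ has a neighbor of color~2 in $X$, and so $t\in\{s-2,s-1,s,s+1\}$.
In particular, a word adjacent to $y$ has color~1.
If $t=s+1$, the neighbor of color~2 is the trigger in (N2).
This trigger then belongs to $R$, and $y\in Y_R$, a contradiction.
If $q=4$, we are done, because color~4 is available.

Let $q=3$.
By~\eqref{eq:oneblock}, it suffices to show that all marked neighbors of $y$ lie in one block.
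\begin{itemize}
\item If $t=s$, then $y$ lies in a middle block.
The 2-triggers of this block are unmarked, so only the neighbors in (N1) can be marked.
\item If $t=s-1$, the neighbor in (N2) is unmarked.
If $y$ lies in a middle block, only (N1) remains.
Otherwise the neighbors in (N1) and the parent of $y$, if it has one, are unmarked, since all marked vertices of this layer are 2-triggers.
What remains is either a single child or the neighbors in (N4).
\item If $t=s-2$, the neighbors in (N1) and (N3) are unmarked.
The neighbor in (N2) lies in a far layer and is a trigger of a block, so it is unmarked too.
Only (N4) remains.\qedhere
\end{itemize}
\end{proof}

\begin{claim}\label{clm:oneedge}
The only edge of $G_0$ that is monochromatic under $\varphi_R$ is $e_R$.
\end{claim}

\begin{proof}
No edge inside $W$ is monochromatic, and neither is any edge at a vertex colored by (Y3).

Let $y$ be colored by (Y1).
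Its neighbors in (N1) and (N2) have color~3 if its block is left, and color~2 if its block is right.
In both cases this differs from the color of $y$.
The edges in (N3) are not monochromatic by Lemma~\ref{lem:switch}.
If (N4) occurs, then $y$ lies in a left block.
When $y\notin R$, it has color~2, while its neighbors in (N4) have color 1 or~3.
When $y\in R$, it has color~1, and either its neighbors in (N4) form the group $X_R$, which has color~3, or the edge in (N4) is $e_R$.

Let $y\in Y_R$, so that $y$ has color~3.
A word adjacent to $y$ has color~1, and the neighbor in (N2) has color~2.
All other neighbors lie in the layers $s+1$ and $s+2$, where only $X_R$ is marked.
So $e_R$ is the only monochromatic edge with an end in $Y_R$.

It remains to consider an edge between a word $h$ and a 2-trigger $u$ of $h$.
If $u$ lies in a far layer, it has color~1 when $h_s\ne1$, and color~3 when $h_s=1$.
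Otherwise $h_s=2$.
In that case $u$ has color~2 only if $u\in R$, and then $uh=e_R$.
\end{proof}

\subsection{Enforcing the lists}

For $v\in X\cup Y$ and $s\in\mathbb Z_m$, put
\[
L_s(v)=\{\varphi_R(v): R \text{ is a run of } T_s\}.
\]
Let $G$ be obtained from $G_0$ by joining each $v\in X\cup Y$ to every word $h\in W$ that satisfies $h_s\notin L_s(v)$ for all $s$.
No new edge is monochromatic under any $\varphi_R$.
So Claim~\ref{clm:oneedge} holds for $G$ as well.

\begin{claim}\label{clm:lists}
Let $\psi$ be a $q$-coloring of $G$ with $\psi(h)=h_s$ for all $h\in W$, and let $v$ lie in layer $s$ or $s+1$.
Then $\psi(v)\in L_s(v)$, unless $q=3$ and $v$ is a fork other than the root of its tree.
\end{claim}

\begin{proof}
Let $v$ lie in layer $t\in\{s,s+1\}$, and assume that the exception does not apply.

If $v\in Y$, then $1\notin L_i(v)$ for all $i\ne t$.
Moreover, $L_t(v)$ is contained in one of $\{1,2\}$, $\{1,3\}$ and $\{2,\ldots,q\}$.
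Put $c=1$ in this case.

If $v\in X$, then $2\notin L_i(v)$ for all $i\notin\{t,t+1\}$.
The set $L_{t+1}(v)$ has a single element, because (X2) does not depend on the run.
The set $L_t(v)$ is contained in $\{1,2,3\}$, and it has at most two elements unless $v$ is a fork other than the root of $T_t$.
Put $c=2$ in this case.

In both cases $L_i(v)\ne[q]$ for all $i$, and $c\notin L_i(v)$ for all $i$ outside the window at $t$.
Let $a\in[q]\setminus L_s(v)$.
Since $s$ is in that window, there is a word $h$ that is constantly $c$ outside the window, has $h_s=a$, and satisfies $h_i\notin L_i(v)$ for all $i$.
By Lemma~\ref{lem:words}(c), $h\in W$.
So $h$ is a neighbor of $v$ with color $a$, and $\psi(v)\ne a$.
\end{proof}

\begin{claim}\label{clm:notcolorable}
The graph $G$ is not $q$-colorable.
\end{claim}

\begin{proof}
Suppose that $\psi$ is a $q$-coloring of $G$.
By Lemma~\ref{lem:words}(a), after permuting the colors, there is an $s$ with $\psi(h)=h_s$ for all $h\in W$.
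For $v\in V(T_s)$ we have $L_s(v)\subseteq\Lambda(v)$, and the vertices of $T_s$ excepted in Claim~\ref{clm:lists} have $\Lambda(v)=[q]$.
Hence $\psi$ is a $\Lambda$-coloring of $T_s$.
By Lemma~\ref{lem:switch}, there is a run $R$ of $T_s$ in which every $c$-trigger has color $c$, for $c=1,2$.

If $R$ contains a trigger of a word $h$, then this trigger and $h$ are adjacent and both have color $c(h)$, which is impossible.
So $R$ determines groups $X_R$ and $Y_R$ in a block $B$ of layer $s+1$.
Write $e_R=xy$ with $x\in X_R$ and $y\in Y_R$.

By Claim~\ref{clm:available}, $L_s(y)\subseteq\{2,3\}$.
As $y$ is adjacent to a trigger of color~2, Claim~\ref{clm:lists} gives $\psi(y)=3$.
The vertex $x$ is adjacent to a trigger of color~1.
It is also adjacent to the guard $z$ of $B$, and $\psi(z)=2$ because $L_s(z)=\{2\}$.
If $q=4$, then $\psi(x)\ne4$ by Claim~\ref{clm:lists}.
Thus $\psi(x)=3=\psi(y)$, a contradiction.
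\end{proof}

\begin{claim}\label{clm:connected}
The spanning subgraph of $G$ formed by its critical edges remains connected after the deletion of any set of fewer than $\varepsilon N$ vertices.
\end{claim}

\begin{proof}
By Claims~\ref{clm:oneedge} and~\ref{clm:notcolorable}, all edges of the blocks are critical, and so are all edges between a word and its triggers.

Let $u$ be a 1-trigger of a block $B$ of layer $s+1$, and let $x$ be a vertex of the group matched with $u$.
We show that $ux$ is critical.
Since $B$ is connected, it has an edge $xy$.
Let $R$ be the run of $T_s$ with $e_R=xy$, and change $\varphi_R$ by giving $x$ color~1.
The vertices of $Y$ with color~1 are the links of $R$, and among these only $u$ is adjacent to $x$.
If $x$ is a trigger of a word $h$, then $h_s=2$.
Every other word $h$ adjacent to $x$ satisfies $h_s\notin L_s(x)$, and $1\in L_s(x)$ because some run of $T_s$ avoids $u$.
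So $ux$ is now the only monochromatic edge, as required.

Now delete fewer than $\varepsilon N$ vertices.
What remains of each block is connected, by Lemma~\ref{lem:block}.
By Claim~\ref{clm:place}(b) and the previous paragraph, block $i$ of layer $s+1$ is joined to block $\lceil i/3\rceil$ of layer $s$ by a matching of $N$ critical edges, and one of these edges survives.
As $\lceil i/3\rceil<i$ for $i>1$, every block is connected to block~1 of some layer.
The case $i=1$ shows that the first blocks of all layers are connected to each other.
Finally, every remaining word is joined by a critical edge to a remaining trigger.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:construction}]
The graph $G$ has exactly $n$ vertices.
The lemma follows from Claims~\ref{clm:notcolorable} and~\ref{clm:connected} together with~\eqref{eq:N}.
\end{proof}

\section{Proof of Theorems~\ref{thm:four} and~\ref{thm:five}}\label{sec:proof}

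Let $G$ be a 4-critical graph with $n$ vertices and minimum degree $\delta$.
The subgraph given by Lemma~\ref{lem:sparse} is $G$ itself.
Hence $\delta n/2\le27n\cdot2^{8n/\delta}$, that is,
\[
\delta\log(\delta/54)\le8n .
\]
We may assume that $\delta\ge n/\log n$.
Then $\log(\delta/54)=(1-o(1))\log n$, and Theorem~\ref{thm:four}(a) follows.

Now let $q\in\{3,4\}$, and let $G$ be the graph of Lemma~\ref{lem:construction}.
Let $G^*$ be a minimal subgraph of $G$ that is not $q$-colorable.
Then $G^*$ is $(q+1)$-critical.
It contains every critical edge $e$ of $G$, since otherwise it would be a subgraph of the $q$-colorable graph $G-e$.
Therefore $G^*$ has all $n$ vertices of $G$, and its connectivity is at least that of the subgraph formed by the critical edges.
For $q=3$ this proves Theorem~\ref{thm:four}(b), and for $q=4$ it proves Theorem~\ref{thm:five}.
\qed

\end{document}
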